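# Densest k-Subgraph is quasi-NP-hard to approximate within $2^{(\log N)^{1/4-\varepsilon}}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Unless NP has deterministic quasi-polynomial-time algorithms, Densest $k$-Subgraph on $N$ vertices cannot be approximated within $2^{(\log N)^{1/4-\varepsilon}}$. Under this assumption, even hardness for every constant factor was open. The same construction shows that Network Flow Interdiction is hard to approximate within $N^{\Omega(1/\log\log N)}$. The main new tool is a constant-degree Reed–Solomon code that is a lossless expander for sets far larger than its block length. The proof does not use the PCP theorem.

## 1. Introduction

*Densest $k$-Subgraph* (DkS) asks for $k$ vertices of a graph that induce as many edges as possible. *Network Flow Interdiction* (NFI) asks for a set of edges, within a budget, whose removal minimizes the maximum $s$–$t$ flow. We write $\mathrm{QP}=\mathrm{DTIME}(2^{\mathrm{polylog}\,n})$.

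### Previous results

The best approximation ratio for DkS is $O(N^{1/4+\varepsilon})$ [4]. The known lower bounds are of three kinds.

* **Some constant factor.** Feige [9] ruled out a PTAS under an average-case hypothesis. Khot [14] did so assuming that NP has no randomized subexponential algorithms. In 2026, Rashkovits [20] derived NP-hardness for some constant factor from OpenAI's work on Uniform Sparsest Cut. He also reports a similar result by Czupor.
* **Every constant factor, or more, under special conjectures.** Such bounds follow from the Small Set Expansion Hypothesis [19], from average-case hypotheses [1], and from a conjecture on 2-CSPs [7].
* **Almost polynomial factors under exponential-time hypotheses.** Manurangsi [17] proved hardness $N^{1/(\log\log N)^{O(1)}}$ under the Exponential Time Hypothesis (ETH). A refutation of ETH has since been announced [21], and a version of his result under a weaker "Almost-ETH" has appeared. His reduction has nearly exponential size, so it gives nothing under $\mathrm{NP}\not\subseteq\mathrm{QP}$.

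For NFI, Chestnut and Zenklusen [5] gave a $2(|V|-1)$-approximation. The known hardness of approximation is inherited from DkS and its hypergraph variants [5, 6, 10].

### New results

**Theorem 1.** For every $\varepsilon\in(0,1/4)$ there is a deterministic quasi-polynomial-time reduction from 3-Coloring that outputs a simple bipartite graph on $N$ vertices and integers $k,\Delta$ with the following properties.

* If the input is 3-colorable, some $k$ vertices induce a $\Delta$-regular graph.
* Otherwise, every subgraph on at most $k^2$ vertices has average degree less than $\Delta\cdot 2^{-(\log N)^{1/4-\varepsilon}}$.

Hence, unless $\mathrm{NP}\subseteq\mathrm{QP}$, DkS has no polynomial-time $2^{(\log N)^{1/4-\varepsilon}}$-approximation. The same holds for finding the fewest vertices that induce a given number of edges.

**Theorem 2.** There is $\kappa>0$ such that, unless $\mathrm{NP}\subseteq\mathrm{QP}$, NFI has no polynomial-time $N^{\kappa/\log\log N}$-approximation. Here $N$ counts vertices and edges. This holds for undirected multigraphs with unit removal costs.

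Unit-cost NFI is equivalent to the $k$-route $s$–$t$ cut problem [16]. By the reduction in [15], Theorem 1 also gives hardness $3/2-\varepsilon$ for Densest At-Least-$k$-Subgraph under the same assumption.

The factor in Theorem 1 is smaller than Manurangsi's, and the gain is in the assumption. Our reductions take quasi-polynomial time, so we do not claim these bounds under $\mathrm P\ne\mathrm{NP}$ alone.

### The idea

Our saturation argument resembles one of Matuschke, McCormick, Oriolo, Peis and Skutella [18, §2]. They encode multicommodity flow using a single interdiction budget. Each commodity can absorb at most a known share of the budget, and the budget is the sum of the shares. One scalar condition therefore forces every commodity to be saturated and correctly routed.

We use density as the scalar condition. The vertices of our graph are labelled planes and labelled points of a grid, and the planes come in $D$ types. Suppose each point can use at most one plane of each type. Then degree close to $D$ forces nearly all types to be saturated, and the labels can be glued into a global solution.

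In [18], arc capacities impose the individual caps. DkS has no capacities, and a cheating solution may pile many labels onto a few positions. We create the caps algebraically: in any set of at most $K$ planes, a small fraction of the edges can be deleted so that the caps hold. Crucially, $K$ is much larger than the entire grid.

## 2. A lossless Reed–Solomon code

Let $c\ge36$ be a multiple of 4, let $h\ge2c^2$ be an integer, and let $p$ be a prime with $h^2<p\le2h^2$. Put

$$F=\mathbb F_p,\quad R=\mathbb F_{p^{c^2}},\quad e=c^2/4,\quad K=h^{c^2/8},\quad T=F^c\times F^c,\quad \ell=|T|=p^{2c}.$$

Call $Y\in R^{c\times c}$ *rigid* if it is not the sum of a matrix of $R$-rank at most 2 and a matrix whose entries all lie in one $e$-dimensional $F$-subspace of $R$. The number of non-rigid matrices is at most

$$p^{4c^3}\cdot p^{c^2e}\cdot p^{ec^2}<p^{c^4}=|R^{c\times c}|.$$

So a rigid $Y$ exists, and exhaustive search finds one in time $p^{O(c^4)}$. Fix it. For $\tau=(\alpha,\beta)\in T$ define the evaluation point

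$$a(\tau)=\sum_{i,j}Y_{ij}\alpha_i\beta_j\in R.$$

Since $Y\neq0$, the Schwartz–Zippel lemma gives

$$\Pr_\tau[a(\tau)=z]\le 2/p\qquad\text{for every }z\in R.\tag{1}$$

The interpolation step below follows the polynomial method for expanders [11], in particular the use of separants by Kalev and Ta-Shma [13]. The second-order step is in the spirit of ruled-surface arguments in incidence geometry [12].

**Lemma 3.** Let $\mathcal G\subseteq R[X]$ be a nonempty set of at most $K$ polynomials of degree at most 5. There are $g\in\mathcal G$ and $T_0\subseteq T$ of density at least $1-5c^4/h$ such that, for all $f\in\mathcal G$ and $\tau\in T_0$,

$$f(a(\tau))=g(a(\tau))\ \Longrightarrow\ f'(a(\tau))=g'(a(\tau)).$$

*Proof.* Identify $R$ with $F^{c^2}$, with coordinates $Z_1,\dots,Z_{c^2}$. Regard $z_f=f(a(\tau))$ and $v_f=f'(a(\tau))$ as vectors of formal polynomials over $F$ in the $2c$ variables $\tau$. The entries of $z_f$ have individual degrees at most 5 and total degree at most 10. For each partial derivative $\partial$ in $\tau$ we have $\partial z_f=(\partial a)v_f$, where the product is taken in $R[\tau]$.

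*Step 1: interpolation.* Among any $e$ of the coordinates there is a nonzero polynomial $Q$ over $F$, of individual degrees below $h$, with $Q(z_f)\equiv0$ for all $f\in\mathcal G$. Indeed, there are $h^e$ unknown coefficients, and the number of linear conditions is at most

$$K(5eh)^{2c}\le h^{c^2/8+4c}<h^e.$$

Let $r=c^2-e$. Start with $\mathcal G_0=\mathcal G$ and all coordinates available. For $k=1,\dots,r$ do the following.

Choose a nonzero $Q_k$ in the available coordinates, of least total degree, such that $Q_k(z_f)\equiv0$ for all $f\in\mathcal G_{k-1}$. It is nonconstant and has degree below $eh<p$. So some partial derivative $S_k=\partial Q_k/\partial Z_{j_k}$ is nonzero. Put

$$\mathcal G_k=\{f\in\mathcal G_{k-1}:S_k(z_f)\not\equiv0\},$$

which is nonempty by minimality. Then make $Z_{j_k}$ unavailable.

At any $z$ where all $S_k(z)\ne0$, the differentials $dQ_k(z)$ form a triangular system with nonzero diagonal. Their common kernel $W(z)\subseteq R$ therefore has $F$-dimension $e$.

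*Step 2: choice of $g$.* For $f\in\mathcal G_r$, let $M_f(\tau)$ be the matrix over $F[\tau]$ of the linear map

$$u\longmapsto\big(dQ_k(z_f)[(\partial a)u]\big)_{k,\partial}.$$

It has $c^2$ columns. Differentiating $Q_k(z_f)\equiv0$ gives $M_fv_f=0$.

Choose $g\in\mathcal G_r$ to maximize the rank $\rho$ of $M_g$ over $F(\tau)$. Fix a nonzero $\rho\times\rho$ minor of $M_g$, taken to be 1 if $\rho=0$. Let $T_0$ be the set where this minor and all $S_k(z_g)$ are nonzero. Each matrix entry and each $S_k(z_g)$ has degree at most $10eh$. Hence $T\setminus T_0$ has density at most $20c^2eh/p\le5c^4/h$.

*Step 3: collisions.* Suppose $\tau_0\in T_0$, $f\in\mathcal G$, and $z_f(\tau_0)=z_g(\tau_0)=z$. All $S_k(z)$ are nonzero, so $f\in\mathcal G_r$. The matrix $M_f(\tau_0)=M_g(\tau_0)$ has rank $\rho$. By the choice of $g$, both $M_f$ and $M_g$ have rank exactly $\rho$ over $F(\tau)$.

If a polynomial matrix attains its generic rank at $\tau_0$, every kernel vector at $\tau_0$ extends to a rational kernel vector that is regular at $\tau_0$. To see this, keep the non-pivot coordinates constant and apply Cramer's rule. Thus there are rational vectors $u,\tilde u$, regular at $\tau_0$, with

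$$M_gu=0,\quad u(\tau_0)=v_f(\tau_0),\qquad M_f\tilde u=0,\quad \tilde u(\tau_0)=v_g(\tau_0).$$

Write $a_i=\partial a/\partial\alpha_i$ and $b_j=\partial a/\partial\beta_j$, and let $Q$ be any $Q_k$. Differentiate $dQ(z_g)[a_iu]=0$ in $\beta_j$, and differentiate $dQ(z_f)[b_j\tilde u]=0$ in $\alpha_i$. At $\tau_0$ this gives

$$d^2Q(z)[b_jv_g,\,a_iv_f]+dQ(z)[Y_{ij}v_f+a_i\,\partial_{\beta_j}u]=0,$$

$$d^2Q(z)[a_iv_f,\,b_jv_g]+dQ(z)[Y_{ij}v_g+b_j\,\partial_{\alpha_i}\tilde u]=0.$$

The Hessian is symmetric. Subtracting, with $\lambda=v_f(\tau_0)-v_g(\tau_0)$, we get

$$\lambda Y_{ij}+a_i\,\partial_{\beta_j}u-(\partial_{\alpha_i}\tilde u)\,b_j\in W(z)\qquad\text{for all }i,j.$$

The last two terms form a matrix of $R$-rank at most 2. If $\lambda\ne0$, dividing by $\lambda$ contradicts rigidity, since $\lambda^{-1}W(z)$ has dimension $e$. So $\lambda=0$. ∎

**Lemma 4 (losslessness).** Let $\mathcal G\subseteq R[X]^q$ consist of at most $K$ tuples of polynomials of degree at most 5. There are sets $T_g\subseteq T$ for $g\in\mathcal G$, each of density at least $1-25qc^4/h$, such that

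$$f\ne g,\ \ \tau\in T_f\cap T_g\ \Longrightarrow\ f(a(\tau))\ne g(a(\tau)).$$

*Proof.* First let $q=1$. Apply Lemma 3, assign $T_0$ to the polynomial it selects, remove that polynomial, and repeat. If two polynomials agree at $a(\tau)$ for a $\tau$ assigned to both, then so do their derivatives.

Do this separately for each family $\{g^{(j)}:g\in\mathcal G\}$, for $j=0,\dots,4$. Let $T_g$ be the intersection of the five sets assigned to $g,g',\dots,g^{(4)}$. Agreement at $a(\tau)$ with $\tau\in T_f\cap T_g$ now propagates to all derivatives of order at most 5. Since $p>5$, it forces $f=g$.

For general $q$, treat each component separately and intersect the resulting sets. ∎

## 3. A low-degree test

We need a version of the axis-parallel test of Babai, Fortnow and Lund [2] for these evaluation points. Let $m\ge2$ and $p\ge20m$, and fix degree bounds $d_1,\dots,d_m\le5$. Apply $a$ coordinatewise to tuples.

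For $f:T^j\to R$, consider a line in direction $i$. Take the relative distance of $f$, on that line, from the nearest function $\tau\mapsto L(a(\tau))$ with $\deg L\le d_i$. Let $\mathrm{err}_i(f)$ be the average of this distance over all such lines. Put $\gamma=10/p$ and

$$\delta(f)=\sum_{i\le j}(\mathrm{err}_i(f)+\gamma).$$

**Lemma 5.** If $f:T^m\to R$ has $\delta(f)\le1/80$, there is a polynomial $P$ with $\deg_{X_i}P\le d_i$ for all $i$ and $\Pr_y[f(y)\ne P(a(y))]\le2\delta(f)$.

*Proof.* Let $\theta_j=(1+1/m)^{m-j}/80\le3/80$. We prove the conclusion for $f:T^j\to R$ with $\delta(f)\le\theta_j$, by induction on $j$. The case $j=0$ is trivial.

Let $f_\tau=f(\cdot,\tau)$. For $y\in T^{j-1}$ let $L_y$ be a nearest polynomial on the line $(y,\cdot)$, and put $\omega(\tau)=\Pr_y[f(y,\tau)\ne L_y(a(\tau))]$. Then $\mathbb E_\tau[\delta(f_\tau)+\omega(\tau)]\le\theta_j$. By Markov's inequality, at least a $1/(m+1)$ fraction of all $\tau$ satisfy $\delta(f_\tau)+\omega(\tau)\le\theta_{j-1}$. This fraction exceeds $\gamma$, so by (1) we can choose $d_j+1$ such $\tau$ with distinct values $a(\tau)$.

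For each chosen $\tau$, induction gives a polynomial $P_\tau$ with $P_\tau(a(y))=L_y(a(\tau))$ for all but a $2\theta_{j-1}$ fraction of $y$. Interpolate these polynomials in $X_j$ to obtain $P$. Then $P(a(y),\cdot)=L_y$ for all but a $12\theta_{j-1}$ fraction of $y$. So the set $E$ on which $f=P\circ a$ has density $\sigma\ge1-39/80>1/2$.

Consider any axis-parallel line, with nearest polynomial $L$ at distance $\zeta$. If $P$ restricts to $L$, then $E$ has density $1-\zeta$ on the line. Otherwise it has density at most $\zeta+\gamma$, by (1). In both cases the variance of $1_E$ on the line is at most $\zeta+\gamma$. The Efron–Stein inequality $\mathrm{Var}\le\sum_i\mathbb E\,\mathrm{Var}_i$ gives $\sigma(1-\sigma)\le\delta(f)$. Hence $1-\sigma\le2\delta(f)$. ∎

## 4. The plane–point graph

Let $G_0$ be an instance of 3-Coloring. Pad it so that its vertex set is $\{\pm1\}^\mu$, with $\mu$ sufficiently large. Put

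$$\nu=\lceil\log_2 2\mu\rceil,\quad m=2\mu+\nu,\quad w=5+6\nu\le m,\quad D=\binom m2,\quad\eta=m^{-12}.$$

We use Section 2 with $c\ge112m$, so in particular $p\ge10m^3$. The values of $c$ and $h$ are fixed in Sections 6 and 7.

### Arithmetization

We use a vanishing certificate on the cube, as in [3]. Split the variables $X_1,\dots,X_m$ into two blocks of size $\mu$ and a last block, indexed by $J$, of size $\nu$. Let $\mathrm{Eq}$ and $\mathrm{Adj}$ be the multilinear extensions, in the first two blocks, of the 0/1 indicators of equality and adjacency in $G_0$. Let $\chi_1,\dots,\chi_{2\mu}$ be distinct multilinear monomials in the last block.

A *label* is a tuple $(A,B,G,(E_j,E'_j)_{j\in J})\in R^w$, where $A,B\in R$ and $G,E_j,E'_j\in R^3$. Define

$$\Psi=\big(A^3-A,\ \ \mathrm{Eq}\cdot(A-B),\ \ \mathrm{Adj}\cdot(A^2+AB+B^2-1)\big),\qquad Z=\sum_{i\le2\mu}\chi_i\,(X_i^2-1),$$

$$\Phi(X;\text{label})=\Psi-ZG+\sum_{j\in J}\big(X_jE_j+(X_j^2-1)E'_j\big).$$

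A $w$-tuple of polynomials, indexed like a label, is *admissible* if:

* all individual degrees are at most 5;
* $A$ involves only the first block, and $B$ only the second;
* $E_j$ does not involve $X_j$.

Thus admissibility is a list of individual degree bounds, each equal to 0 or 5.

**Lemma 6.** $G_0$ is 3-colorable if and only if some admissible $P\in R[X_1,\dots,X_m]^w$ satisfies $\Phi(X;P(X))\equiv0$.

*Proof.* For $A,B\in\{0,\pm1\}$, we have $A^2+AB+B^2=1$ exactly when $A\ne B$. So $\Psi$ vanishes on $\{\pm1\}^{2\mu}$ exactly when $A$ and $B$ restrict to the same proper coloring with colors $0,\pm1$.

Suppose $\Phi\equiv0$. Fix the first $2\mu$ variables in $\{\pm1\}$, so that $Z=0$, and average over the last block in $\{\pm1\}^J$. This gives $\Psi=0$.

Conversely, let $A$ and $B$ be the multilinear extensions of a proper coloring. Successive division gives $\Psi=\sum_{i\le2\mu}(X_i^2-1)G_i$, where the $G_i$ involve only the first two blocks and have individual degrees at most 3. Put $G=\sum_i\chi_iG_i$.

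The $\chi_i$ are orthonormal on $\{\pm1\}^J$, so $ZG-\Psi$ averages to zero over the last block. Divide $ZG-\Psi$ by the polynomials $X_j^2-1$ for $j\in J$, and call the quotients $E'_j$. The remainder is multilinear in the last block and has zero constant term in that block. It therefore equals $\sum_jX_jE_j$ with $E_j$ free of $X_j$. All individual degrees are at most 5. ∎

### The graph

A *point* is a position $x\in T^m$ together with a label $\lambda\in R^w$ such that $\Phi(a(x);\lambda)=0$.

A *plane of type $\{i,j\}$* consists of a *cell*, which fixes $x_k\in T$ for all $k\notin\{i,j\}$, and an admissible tuple $P\in R[X_i,X_j]^w$. We require $(x,P(a(x_i),a(x_j)))$ to be a point for each of the $\ell^2$ choices of $(x_i,x_j)$. These are the points of the plane.

An *$i$-line* is defined in the same way with one free coordinate. Fixing $x_j$ in a plane of type $\{i,j\}$ gives an $i$-line.

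Let $\mathcal H$ be the bipartite graph joining each plane to its $\ell^2$ points. It has $h^{O(wc^2)}$ vertices and can be built in time $h^{O(c^4)}$. Put $\xi=200wc^4/h$. We identify a subgraph of $\mathcal H$ with its planes-by-points 0/1 matrix, and $\|\cdot\|$ denotes the spectral norm.

**Proposition 7.**

(a) If $G_0$ is 3-colorable, there are $D\ell^{m-2}$ planes whose neighborhood consists of $\ell^m$ points, each lying on exactly $D$ of these planes.

(b) Otherwise, for every set $U$ of at most $K$ planes there is a subgraph $\Gamma$ of the edges at $U$ that keeps at least $(1-\xi)\ell^2$ edges at each plane of $U$ and satisfies

$$\|\Gamma\|^2\le(1-\eta)D\ell^2.$$

For (a), restrict the tuple from Lemma 6 to every cell. We prove (b) next.

## 5. Proof of Proposition 7(b)

### Step 1: creating the caps

For each plane cell of type $\{i,j\}$ with $i<j$, consider the planes of $U$ on that cell. Expanding in powers of $X_i$, view their tuples as elements of $R[X_j]^{6w}$. Lemma 4 assigns a set $T_\pi$ to each such plane $\pi$.

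For each line cell, consider the distinct lines on it that are restrictions of planes of $U$. There are at most $K$ of them. Lemma 4, with $q=w$, assigns a set $T_L$ to each such line $L$.

Let $v$ be the point of $\pi$ at position $x$, and let $L_i,L_j$ be the two lines of $\pi$ through $v$. Keep the edge $\pi v$ in $\Gamma$ if

$$x_j\in T_\pi,\qquad x_i\in T_{L_i},\qquad x_j\in T_{L_j}.$$

Each plane loses at most a fraction $(6w+w+w)\cdot25c^4/h=\xi$ of its edges. Lemma 4 gives two properties.

**(U1)** All $\Gamma$-neighbors of a point $v$ whose type contains $i$ have the same $i$-line through $v$. Indeed, these lines lie on one cell and agree at $x_i$, which belongs to each of their sets. When $v$ has such a neighbor, we call this line *the $i$-line of $v$*.

**(U2)** A point has at most one $\Gamma$-neighbor of each type $\{i,j\}$. Indeed, by (U1) two such planes have the same restriction at $x_j$, which belongs to both of their sets.

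Assume now that $\|\Gamma\|^2>(1-\eta)D\ell^2$. We show that $G_0$ is 3-colorable.

### Step 2: saturation

The matrix $M=\Gamma^{\mathsf T}\Gamma/(D\ell^2)$ is symmetric and nonnegative. By (U2), its row sums are at most 1. Let $\psi\ge0$ be a top unit eigenvector. Then

$$\sum M_{vv'}\psi_v\psi_{v'}\ge1-\eta,\qquad\sum M_{vv'}(\psi_v-\psi_{v'})^2\le2\eta.$$

For $x,y\ge0$ we have $\min(x,y)^2\ge xy-x|x-y|$. With Cauchy–Schwarz, this gives

$$\sum M_{vv'}\min(\psi_v^2,\psi_{v'}^2)\ge1-\eta-\sqrt{2\eta}\ge1-3\sqrt\eta.$$

Integrating over the level sets of $\psi^2$, we find a nonempty set $\Omega$ of points with $1_\Omega^{\mathsf T}M1_\Omega\ge(1-3\sqrt\eta)|\Omega|$.

For a plane $\pi$, let $N_\pi$ be its set of $\Gamma$-neighbors in $\Omega$, viewed as a subset of $T^2$. For $v\in\Omega$, put $\phi_{ij}(v)=|N_\pi|/\ell^2$ if $v$ has a $\Gamma$-neighbor $\pi$ of type $\{i,j\}$, and $\phi_{ij}(v)=0$ otherwise. Since $1_\Omega^{\mathsf T}\Gamma^{\mathsf T}\Gamma1_\Omega=\sum_\pi|N_\pi|^2$, we obtain

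$$\sum_{\{i,j\}}\mathbb E_{v\in\Omega}\,\phi_{ij}(v)\ge D-3D\sqrt\eta.$$

Each of the $D$ terms is at most 1. Hence **every** term is at least $1-3D\sqrt\eta$.

Fix $i\neq j$. Let $v\in\Omega$ have position $x$, and let $\tau,\sigma\in T$. Say that $(v,\tau,\sigma)$ *closes* in directions $i,j$ if $v$ has a $\Gamma$-neighbor $\pi$ of type $\{i,j\}$ with $\{x_i,\tau\}\times\{x_j,\sigma\}\subseteq N_\pi$.

By two applications of Cauchy–Schwarz, $N_\pi$ contains at least $|N_\pi|^4/\ell^4$ ordered, possibly degenerate, rectangles. So a uniformly random triple closes with probability at least

$$\mathbb E\,\phi_{ij}^3\ge(\mathbb E\,\phi_{ij})^3\ge1-9D\sqrt\eta\ge1-5m^{-4}.\tag{2}$$

### Step 3: gluing

We now treat $\Omega$ as an approximate cover of the grid (compare [8]) and extract one sheet.

For $v\in\Omega$, let $v^{i\to\tau}$ be the point of the $i$-line of $v$ whose $i$-th coordinate is $\tau$. This *move* is defined only if $v$ has an $i$-line, the new point lies in $\Omega$, and the new point has the same $i$-line. Moves have two properties.

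* If $(v,\tau,\sigma)$ closes in directions $i,j$, then $(v^{i\to\tau})^{j\to\sigma}$ and $(v^{j\to\sigma})^{i\to\tau}$ are defined and equal. This follows from (U1).
* The partial map $(v,\tau)\mapsto(v^{i\to\tau},x_i)$ on $\Omega\times T$ is its own inverse, hence injective.

Start from a uniform $v\in\Omega$ and apply moves in any fixed sequence of directions, with independent uniform targets. By the second property, each point of $\Omega$ is reached with probability at most $1/|\Omega|$.

Choose $v\in\Omega$ and $y\in T^m$ uniformly and independently. For $I\subseteq[m]$, let $v_I$ be the result of applying the moves $k\to y_k$ for $k\in I$, in increasing order of $k$. For distinct $i,j\notin I$, let $\mathcal B(I,i,j)$ be the event that $v_I$ is defined but $(v_I,y_i,y_j)$ does not close in directions $i,j$. The pair $(y_i,y_j)$ is independent of $v_I$. By (2), this event has probability at most $5m^{-4}$.

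Let $\mathcal B_i$ be the union of the events

$$\mathcal B([j-1],j,j+1)\quad(1\le j<m),\qquad\mathcal B([j-1]\setminus\{i\},i,j)\quad(i<j\le m).$$

Then $\Pr[\mathcal B_i]\le10m^{-3}$. Suppose $\mathcal B_i$ does not occur. The first group of events shows that every $v_{[j]}$ is defined. The second shows, by induction on $j\ge i$, that $v_{[j]}=(v_{[j]\setminus\{i\}})^{i\to y_i}$. In particular,

$$v_{[m]}\text{ is the point at }y_i\text{ on the }i\text{-line of }v_{[m]\setminus\{i\}}.\tag{3}$$

That line does not depend on $y_i$.

Fix $v$ with $\sum_i\Pr_y[\mathcal B_i]\le10m^{-2}$. Let $f(y)\in R^w$ be the label of $v_{[m]}$, or 0 if $v_{[m]}$ is undefined. By (3), each component $f_r$, with its admissible degree bounds, satisfies

$$\delta(f_r)\le10m^{-2}+10m/p\le11m^{-2}.$$

Lemma 5 gives an admissible tuple $P$ with $\Pr_y[f(y)\ne P(a(y))]\le22wm^{-2}$. When $v_{[m]}$ is defined, it is a point at position $y$. Therefore

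$$\Pr_y[\Phi(a(y);P(a(y)))=0]\ge1-(22w+10)m^{-2}>1/2.$$

Each component of $\Phi(X;P(X))$ has individual degrees at most 15. By (1) and the usual Schwartz–Zippel induction, a nonzero component would vanish at $a(y)$ with probability at most $30m/p<1/2$. So $\Phi(X;P(X))\equiv0$, and $G_0$ is 3-colorable by Lemma 6. ∎

## 6. Proof of Theorem 1

Fix an integer $C\ge4/\varepsilon$, and set

$$t=m^C,\qquad c=112mt,\qquad h=2^t,\qquad k=2(D\ell^m)^t,\qquad\Delta=(D\ell^2)^t.$$

The left side of the output graph has $\ell^{2t}$ copies of each $t$-tuple of planes. The right side has $D^t$ copies of each $t$-tuple of points. Two vertices are adjacent if their tuples are adjacent in $\mathcal H$ in every coordinate. Add isolated vertices if necessary so that $N\ge k$. Then

$$\log N=O(t\cdot wc^2\log h)=O(m^{4C+3}).$$

Since $m=O(\log|V(G_0)|)$, the whole construction takes quasi-polynomial time.

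**Completeness.** Take all copies of all tuples of the planes and points in Proposition 7(a). This selects $(D\ell^m)^t$ vertices on each side, and they induce a $\Delta$-regular graph.

**Soundness.** Consider $k_1$ left vertices and $k_2$ right vertices, with $k_1+k_2\le k^2$. Let $U$ be the set of planes that occur in the chosen left vertices. Since $\ell\le h^{6c}$ and $2tD\le h^{cm}$,

$$|U|\le tk^2\le(2tD\ell^m)^{2t}\le h^{14cmt}=K.$$

Take $\Gamma$ from Proposition 7(b). Let the vectors $x$ and $y$ record how many copies of each plane tuple and each point tuple were chosen. Then $\|x\|^2\le\ell^{2t}k_1$ and $\|y\|^2\le D^tk_2$. The number of induced edges that lie in $\Gamma$ in every coordinate is

$$x^{\mathsf T}\Gamma^{\otimes t}y\le\|\Gamma\|^t\,\|x\|\,\|y\|\le(1-\eta)^{t/2}\Delta\sqrt{k_1k_2}.$$

Each chosen left vertex has at most $t\xi\Delta$ other edges. Since $\xi=2^{-t}\,\mathrm{poly}(t)$, for large $m$ the average degree is at most

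$$\big((1-\eta)^{t/2}+2t\xi\big)\Delta\le2^{-\eta t/2}\Delta.$$

Finally, $\eta t/2=m^{C-12}/2$, while $(\log N)^{1/4-\varepsilon}=O(m^{C+1-4C\varepsilon})=O(m^{C-15})$. This proves the stated gap.

For the minimization version, ask for $k\Delta/2$ edges. If $G_0$ is 3-colorable, $k$ vertices suffice. Otherwise at least $\min(k^2,\,2^{\eta t/2}k)=2^{\eta t/2}k$ vertices are needed. ∎

## 7. Proof of Theorem 2

Now set $c=112m$ and $h=m^{20}$, so that $\xi\le\eta/8$ for large $m$. We may assume that $\mathcal H$ has a plane, since otherwise $G_0$ is not 3-colorable. Write $\mathcal N(U)$ for the neighborhood of $U$ in $\mathcal H$, and put

$$L=2/\eta,\qquad b_1=(L+1)\ell^2,\qquad b_0=LD.$$

Call a set $U$ of planes *profitable* if $b_1|U|>b_0|\mathcal N(U)|$. The set in Proposition 7(a) is profitable.

Suppose $G_0$ is not 3-colorable and $0<|U|\le K$. Proposition 7(b) gives

$$(1-\xi)\ell^2|U|\le\sqrt{(1-\eta)D\ell^2\,|U|\,|\mathcal N(U)|}.$$

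Hence $D|\mathcal N(U)|\ge(1+\eta/2)\ell^2|U|$, and $U$ is not profitable. So in this case every profitable set has more than $K$ planes.

**The network.** Let $\Lambda$ be $b_1$ times the number of planes. The interdictor may remove $\mathsf B=\Lambda(|E(\mathcal H)|+1)-1$ edges. The nodes are a source $s$, a sink $t$, and the vertices of $\mathcal H$. The following *heavy* edges have capacity $\mathsf BK$:

* $b_1$ parallel edges between $s$ and each plane;
* $b_0$ parallel edges between each point and $t$;
* for each edge $\pi v$ of $\mathcal H$, $\Lambda$ copies of each of $sv$, $v\pi$ and $\pi t$.

In addition, $\mathsf B$ *light* edges of capacity 1 join each plane to $t$.

Consider a cut whose source side contains the set $U$ of planes and the set $V$ of points. It contains $\mathsf B|U|$ light edges. The path $s,v,\pi,t$ crosses it three times if $\pi\in U$ and $v\notin V$, and once otherwise. If $q$ edges of $\mathcal H$ are of the first kind, the number of heavy edges in the cut is

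$$\mathsf B+1+2\Lambda q+b_0|V|-b_1|U|.$$

Since $b_1|U|\le\Lambda$, this is at most $\mathsf B$ exactly when $V\supseteq\mathcal N(U)$ and $b_1|U|>b_0|V|$.

**Completeness.** Take $U$ from Proposition 7(a) and $V=\mathcal N(U)$. Removing the heavy edges of this cut leaves a maximum flow of at most $\mathsf BD\ell^{m-2}$.

**Soundness.** Remove any $\mathsf B$ or fewer edges, and consider any cut. If it retains a heavy edge, its capacity is at least $\mathsf BK$. Otherwise its set $U$ is profitable, so $|U|\ge K+1$ and at least $\mathsf BK$ light edges remain. Hence the maximum flow is at least $\mathsf BK$.

The gap is at least $K/(D\ell^m)\ge h^{14cm-7cm}=h^{c^2/16}$. The size of the network satisfies $2^m\le N\le h^{O(wc^2)}$. Since $w=O(\log m)=O(\log\log N)$, the gap is $N^{\Omega(1/\log\log N)}$. The reduction takes quasi-polynomial time. ∎
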